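\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{alg}[prop]{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A universal power law]{On the universal power law for compatible martensitic avalanches and random Apollonian packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a nucleation model in which smooth convex plates appear at uniformly random points of the untransformed region and expand until first contact. Following Della Porta, R\"uland, Taylor and Zillinger, we make the model mechanically compatible by filling the plates with convex integration building blocks. For round plates the covering is the random Apollonian packing, whose power law has been observed numerically since the 1990s. We prove this law in every dimension $d\ge2$ and for every finite family of smooth, uniformly convex shapes: almost surely the number of plates larger than $r$ is $\Xi\,r^{-D}(1+O(r^\eps))$. Here $\Xi>0$ is random, while $D\in(d-1,d)$ is deterministic and independent of the specimen. The exponent also determines exactly how the covering limits the Sobolev regularity of the microstructure.
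\end{abstract}

\maketitle

\section{Introduction}

When a shape-memory alloy is cooled, austenite gives way to several variants of martensite. In the variational theory \cite{BJ} these are described by a compact set $K\subset\R^{d\times d}$ of energy wells. The \emph{stress-free} states of a specimen $\Omega$ with affine boundary data solve
\begin{equation}\label{incl}
\nabla y\in K\ \text{ a.e. in }\Omega,\qquad y=Mx\ \text{ on }\partial\Omega .
\end{equation}
In experiments the transformation proceeds through a sequence of sudden events, or \emph{avalanches}. Their sizes follow power laws whose exponents are largely insensitive to the sample \cite{CMOPV}.

The models in \cite{BCH,CH,TIVP} attribute this to geometry: plates nucleate at random, never transform back, and are stopped by earlier plates. Della Porta, R\"uland, Taylor and Zillinger \cite{DPRTZ} added \emph{mechanical compatibility} by placing a solution of \eqref{incl} in each plate. Their aim was to understand how such dynamics produce universal power laws. As a proxy they proved that $\nabla y\in W^{s,p}$ for small $sp$, and they examined the length scale distribution numerically.

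In these models a plate cuts a region into pieces which then evolve independently. The power laws of \cite{CH} rest on this branching structure. In \cite{DPRTZ} rectangles are preferred to tapered nuclei, partly because the covering is then easier to control. Real plates do taper (see for instance \cite{BDI}), and a smooth plate which stops at first contact cuts off nothing. In this article we prove the power law for such a fully interacting model.

\subsection{The model and the main results}
Let $d\ge2$. We fix \emph{shapes} $S_1,\dots,S_I\subset\R^d$ and probabilities $p_1,\dots,p_I>0$. The shapes are compact convex sets of equal volume $|S|$, with $0$ in their interior and with smooth boundary of positive curvature. Examples are a single ball, or flat ellipsoids aligned with the habit planes. On the specimen $\Omega\neq\emptyset$ we assume that
\begin{equation}\label{D}\tag{D}
\begin{gathered}
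\Omega\text{ is open and bounded, }\quad \R^d\setminus\Omega\text{ is connected},\\
|\{x\in\Omega:\dist(x,\partial\Omega)\le t\}|\le C_\Omega t\quad\text{for all }t>0 .
\end{gathered}
\end{equation}
In step $k$ we choose a uniformly random untransformed point $x_k$ and a random shape $S_{i_k}$. We then transform the largest plate $P_k=x_k+r_kS_{i_k}$ which fits (see Algorithm \ref{alg}). We call $r_k$ its \emph{radius}.

\begin{thm}\label{main}
There are $D\in(d-1,d)$ and $\eps>0$, depending only on the shapes and their probabilities, with the following property. For every $\Omega$ satisfying \eqref{D} there is an integrable random variable $\Xi$ such that, almost surely, $\Xi>0$, the plates cover almost all of $\Omega$, and
\[
\#\{k:\ r_k>r\}=\Xi\,r^{-D}\bigl(1+O(r^{\eps})\bigr)\qquad\text{as }r\to0 .
\]
The implicit constant is random.
\end{thm}

Thus the number of avalanches of volume larger than $v$ is asymptotic to a multiple of $v^{-D/d}$. To leading order, the specimen and the realization enter only through the prefactor.

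Now let $M\notin K$, and let $z_i$ be a Lipschitz solution of \eqref{incl} on $S_i$. Such \emph{building blocks} exist for the planar two-well problem of \cite{DPRTZ} if $M$ is in the relative interior of the quasiconvex hull \cite{MS}. They can then be given some fractional regularity \cite{DPR}. They also exist for the cubic-to-tetragonal wells and suitable $M$ \cite{CDK}. We set
\[
y(x)=Mx_k+r_kz_{i_k}\Bigl(\frac{x-x_k}{r_k}\Bigr)\ \text{ on }P_k,\qquad y(x)=Mx\ \text{ elsewhere}.
\]
The next result makes exact the link between regularity and statistics which is suggested in \cite[Section 1.3]{DPRTZ}.

\begin{thm}\label{reg}
Almost surely, $y$ is a Lipschitz solution of \eqref{incl}, and for all $s\in(0,1)$ and $p\in[1,\infty)$
\[
\nabla y\in W^{s,p}(\Omega)\quad\Longleftrightarrow\quad sp<d-D\ \text{ and }\ \nabla z_i\in W^{s,p}(S_i)\text{ for all }i .
\]
\end{thm}

\begin{rmk}
We characterize $D$ through a renewal equation, but we do not compute its value. The proof uses the smoothness and curvature of the shapes, so polygonal plates are not covered.
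\end{rmk}

\subsection{Context}
For balls the covering is known as the \emph{random Apollonian packing} \cite{Man}. It is the basic model of touch-and-stop or packing-limited growth \cite{ABK,DW}, and it has also been simulated for other shapes \cite{DHA}. For discs, simulations give $D\approx1.56$, and there are mean-field approximations of the exponent \cite{ABK,DW,Auc}. Rigorous results on related stationary packings concern existence, space filling and percolation \cite{HDS}. To our knowledge, neither the power law nor the existence of a universal exponent had been proved, even for discs. For the deterministic Apollonian circle packing, the counting law is a theorem of Kontorovich and Oh \cite{KO}, which relies on a Kleinian group.

Our proof builds on several known ideas:
\begin{itemize}
\item counting by renewal theory \cite{Lal};
\item causal chains in random sequential packing \cite{PY};
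\item regeneration events which depend on the future \cite{SZ};
\item the combination of Harnack, minorization and Lyapunov conditions for killed Markov processes \cite{CV}.
\end{itemize}
Proposition \ref{pack} is an analogue of Larman's bound for sphere packings \cite{Lar}.

\subsection{Forgetting the past}
The radius of a plate is an exact function of its position and of the plate it touches. Hence a perturbation of the initial state can be passed on at undiminished size, while the length scale tends to zero. Moreover, the process is not monotone in its initial state. Two observations overcome this.

First, a plate which passes a perturbation to only one successor can absorb it by moving its own nucleation point. To survive $g$ generations, a perturbation therefore needs about $2^g$ plates. This leads to a Harnack inequality: no hole produces many more small plates than any well-surrounded hole of the same size.

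Second, a plate of given shape has $d+1$ parameters, exactly as many as the group of translations and dilations. A cage grown from a single plate therefore has a law which is independent of the past, up to this symmetry. Such cages yield an exact renewal equation. The Harnack inequality shows that they capture all but a polynomially small fraction of the small plates.

\subsection{Outline of the article}
Sections \ref{s:not} and \ref{s:mod} contain the notation and the model. Section \ref{s:cov} provides covering estimates, and Section \ref{s:loc} localizes the dynamics. The Harnack inequality is proved in Section \ref{s:har} and the renewal equation in Section \ref{s:ren}. Theorems \ref{main} and \ref{reg} follow in Section \ref{s:as}.

\section{Notation}\label{s:not}
\begin{itemize}
\item $B(x,s)$ is an open ball and $B_s=B(0,s)$. For a ball $W$, $2W$ is the concentric ball of twice the radius. $E^t$ is the closed $t$-neighbourhood of $E$, and $d_H$ is the Hausdorff distance.
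\item We normalize the shapes so that $\bar B_\kappa\subset S_i\subset\bar B_1$ with $\kappa>0$, and put $L=2/\kappa$.
\item Cubes $Q$ are open and axis-parallel, with centre $x_Q$ and \emph{diameter} $\ell_Q$. The cube with centre $0$ and diameter $1$ is $Q_0$.
\item A bounded open set $V$ is \emph{admissible} if $V^c=\R^d\setminus V$ is connected. Intersections of admissible sets with balls are admissible.
\item $V$ is \emph{$s$-fine on $E$} if $\dist(x,V^c)\le s$ for all $x\in E$.
\item $V$ has \emph{complexity $n$ in $E$} if $V\cap E$ arises from $E$ by removing at most $n$ closed convex sets.
\item $[U]_\alpha=\int_U\dist(x,U^c)^{-\alpha}dx$. The \emph{Whitney cubes} of a bounded open set $U$ partition it up to a null set and satisfy $\ell_Q\le\dist(Q,U^c)\le4\ell_Q$. Hence $\sum_Q\ell_Q^{d-\alpha}\le C[U]_\alpha$ for $\alpha\in[0,1]$.
\item Unless stated otherwise, $c,C>0$ depend only on the shapes and their probabilities. $O(\ell^\infty)$ means $O(\ell^k)$ for every $k$.
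\end{itemize}

\section{The model}\label{s:mod}

\begin{alg}\label{alg}
Let $V_0=V$ be bounded and open. \emph{Germs} $(x,t)$ arrive according to a Poisson process of unit intensity on $\R^d\times(0,\infty)$. They carry independent marks $i$ with law $(p_i)$.
\begin{itemize}
\item If $x\notin V_{t-}$, the germ is discarded.
\item Otherwise let $r=\sup\{s:x+sS_i\subset V_{t-}\}$ and $V_t=V_{t-}\setminus(x+rS_i)$.
\end{itemize}
\end{alg}

Each accepted germ is uniformly distributed in the current set, so this is the model of the introduction. We write $\E_V$ for expectations and $(\F_t)$ for the filtration of the germs. The process is strong Markov and preserves admissibility. It commutes with translations and with the scaling $(x,t)\mapsto(\rho x,\rho^{-d}t)$. Every germ, accepted or not, lies in $V_t^c$ from its arrival on.

\begin{lem}\label{contact}
Almost surely, each plate meets $V_{t-}^c$ in exactly one point. This point belongs to exactly one of the following sets: $V^c$ and the earlier plates. Given the past, the radius of the next plate has an absolutely continuous law.
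\end{lem}

\begin{proof}
Let $\gamma_i$ be the gauge function of $S_i$. The radius $r(x)=\min_{\xi\notin V_{t-}}\gamma_i(\xi-x)$ is Lipschitz in $x$. At a point of differentiability, every minimizer satisfies $\nabla r(x)=-\nabla\gamma_i(\xi-x)\ne0$. By strict convexity this determines $\xi$, and the coarea formula gives the absolute continuity.

By induction, only finitely many points lie in two of the listed sets, and each of them lies on an earlier plate. A new plate touching such a point has a prescribed normal there. This confines its germ to a ray.
\end{proof}

A plate which touches $V^c$ is a \emph{root} and has \emph{generation} $1$. Any other plate is a \emph{child} of the earlier plate which it touches, its \emph{parent}. Its generation is that of its parent plus one.

\section{Covering estimates}\label{s:cov}

\begin{lem}\label{geo}
\begin{itemize}
\item[(i)] At most $C$ plates of radius at least $\rho$ meet $B(x,\rho)$. All other plates meeting this ball have their germs in $B(x,2\rho)$.
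\item[(ii)] If $V_t$ is $s$-fine on $\bar B(x,Ls)$, then every later plate containing $x$ has radius less than $Ls$.
\item[(iii)] The probability that $V_t$ is not $s$-fine on a given ball of radius $\rho$ is at most $C(1+\rho/s)^de^{-cs^dt}$.
\end{itemize}
\end{lem}

\begin{proof}
Let a plate of radius at least $\rho$ contain a point $\xi$. By convexity it contains a ball of radius $\kappa\rho$ centred within distance $\rho$ of $\xi$. This gives (i) and (ii). For (iii), cover the ball by cubes of diameter $s$ and ask for a germ in each.
\end{proof}

For $x\in V$ let $R(x)$ be the radius of the first plate containing $x$, and let $R(x)=0$ if there is none. For $\alpha\in[0,1)$, with the convention $R^0=1$, we set
\[
X_U(r)=|\{x\in U\cap V:R(x)\le r\}|,\qquad
\Phi_\alpha(V,U)=\E_V\int_{U\cap V}R^{-\alpha}dx .
\]
We abbreviate $X=X_{\R^d}$. Note that $\Phi_\alpha(\rho V,\rho U)=\rho^{d-\alpha}\Phi_\alpha(V,U)$.

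\begin{defi}
A \emph{cell} is a pair $(V,Q)$ with $V$ admissible and $B(x_Q,\ell_Q)\subset V$. We put
\[
\bar\Phi_\alpha=\sup\{\Phi_\alpha(V,Q_0):(V,Q_0)\text{ is a cell}\},\qquad
a=\sup\{\alpha\in[0,1):\bar\Phi_\alpha<\infty\}.
\]
\end{defi}

The exponent in Theorem \ref{main} will be $D=d-a$. Clearly $\bar\Phi_\alpha$ is finite for $\alpha=0$ and for $\alpha<a$. The choice $V=B_1$ shows that $\bar\Phi_\alpha\ge c$. Whitney cubes are cells, so for admissible $V$ and open $U$
\begin{equation}\label{whit}
\Phi_\alpha(V,U)\le C\,[U\cap V]_\alpha\,\bar\Phi_\alpha .
\end{equation}

\begin{prop}\label{pack}
We have $a<1$.
\end{prop}

\begin{proof}
Let $V$ be a cube, and let $\eta\in(0,1)$. Consider a plate $P$ of radius $r>t$. Its collar $P^{\eta t}\setminus P$ has volume at least $c\eta t\,r^{d-1}$.

Let $P'$ be another plate of radius $s>t$, or one of the $2d$ half-spaces forming $V^c$, in which case we set $s=\infty$. The set $P^{\eta t}\cap (P')^{\eta t}$ lies within distance $\eta t$ of a separating hyperplane. By uniform convexity its diameter is at most $C(\eta t\min\{r,s\})^{1/2}$. For $t\le s\le r$, at most $C(r/s)^{d-1}$ plates with radius in $(s,2s]$ come within $2\eta t$ of $P$, since they all lie in $(\partial P)^{6s}$. At most $C$ plates of radius larger than $r$ do so. Summing over dyadic $s$, the union of the sets $P^{\eta t}\cap (P')^{\eta t}$ has volume at most $C\eta^{(d-1)/2}\,\eta t\,r^{d-1}$.

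Fix $\eta$ so small that this is less than half the volume of the collar. The remaining parts of the collars are disjoint, lie in $V$, and avoid all plates of radius larger than $t$. Hence
\[
X(t)\ge c\,t\sum_{r_k>t}r_k^{d-1}\qquad\text{for all }t>0 .
\]
Suppose that $J=\int_VR^{-\alpha}$ is finite for some $\alpha\in(0,1)$. Then $J=|S|\sum r_k^{d-\alpha}>0$. Integrating the last inequality against $t^{-\alpha-1}dt$ gives $J/\alpha\ge cJ/(1-\alpha)$, that is, $\alpha\le1/(1+c)$. By \eqref{whit}, $\bar\Phi_\alpha=\infty$ for all larger $\alpha<1$.
\end{proof}

From now on we fix $a<b<\beta<1$. Constants are uniform in $\alpha\in[0,\beta]$.

Let $V$ be admissible and of complexity $n$ in $Q$. Let $\tau$ be a stopping time, and let $N_\tau$ count the germs in $B(x_Q,2\ell_Q)$ up to time $\tau$. At most $C+N_\tau$ plates meet $Q$ at time $\tau$, and each contributes at most $C\ell_Q^{d-\alpha}$ to $\int_QR^{-\alpha}$. Also, $|Q\cap(\partial P)^t|\le Ct\ell_Q^{d-1}$ for every convex set $P$. Together with \eqref{whit} this gives, on $\{\tau<\infty\}$,
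\begin{align}
[Q\cap V_\tau]_\alpha&\le C(1+n+N_\tau)\ell_Q^{d-\alpha},\label{cplx}\\
\E_V\Bigl[\int_{Q\cap V}R^{-\alpha}\Bigm|\F_\tau\Bigr]&\le C(1+n+N_\tau)\ell_Q^{d-\alpha}\bar\Phi_\alpha.\label{restart}
\end{align}

A cell in a very large void is likely to be swallowed by a single plate. The following notion excludes this. It involves a constant $H\ge5$ which is fixed in Lemma \ref{lyap}.

\begin{defi}
A cell $(V,Q)$ is \emph{shielded} if $V$ is $s$-fine on $\bar B(x_Q,(L+1)s)$ for some $s\in[\ell_Q,H\ell_Q]$.
\end{defi}

If $(V,Q_0)$ is shielded, then $V^c$ meets $\bar B_H\setminus B_1$. By Lemma \ref{geo}(ii), every plate meeting $B_1$ has radius less than $LH$ and has its germ in $B^*:=B_{(L+1)H}$. In particular $\Phi_\alpha(V,Q_0)\ge c$.

\begin{lem}\label{lyap}
For $H$ large enough and every cell $(V,Q_0)$, the Whitney cubes $Q$ of $Q_0\cap V_1$ satisfy
\[
\E_V\sum_{(V_1,Q)\text{ not shielded}}\ell_Q^{d-b}\le\tfrac12 .
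\]
\end{lem}

\begin{proof}
By \eqref{cplx}, $\sum_Q\ell_Q^{d-\beta}$ has a bounded second moment. The cubes with $\ell_Q<H^{-1/2}$ thus contribute at most $CH^{-(\beta-b)/2}$. All other cubes are shielded if $V_1$ is $\sqrt H$-fine on $\bar B_{(L+2)\sqrt H}$. By Lemma \ref{geo}(iii) this fails with a probability which tends to zero as $H\to\infty$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\section{Localization and tracing}\label{s:loc}

We first show that a finely transformed annulus is unlikely to transmit any information. Let $A=\bar B_5\setminus B_2$.

\begin{lem}\label{loc}
For every small $\eta>0$ there is a stopping time $\lambda\in(0,\infty]$, determined by the germs in $A$, with the following properties.
\begin{itemize}
\item[(i)] If $N_t$ counts the germs in $B_2$ up to time $t$, then
\[
\E[1+N_\lambda;\lambda<\infty]\le\omega(\eta):=C\exp(-c\eta^{-1/2}).
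\]
\item[(ii)] Let $V,V'$ be $\eta$-fine on $A$, with $V\cap B_5=V'\cap B_5$. Run both processes with the same germs. On $\{\lambda=\infty\}$ the plates meeting $B_2$ are the same in both.
\end{itemize}
\end{lem}

\begin{proof}
For $j\ge0$ let $\eta_j=2^{-j}\eta$, $n_j=\lceil\eta_j^{-2/3}\rceil$ and $t_{j+1}=\eta_j^{-d-1/2}$, and let $t_0=0$. We say that stage $j$ \emph{fails} in either of two cases:
\begin{itemize}
\item the germs in $A$ up to time $t_{j+1}$ are not $\eta_{j+1}$-dense in $A$;
\item there are $n_j$ germs in $A\times(t_j,t_{j+1}]$ with increasing times and with consecutive distances at most $2L\eta_j$.
\end{itemize}
The first event has probability at most $C\eta_j^{-d}\exp(-c\eta_j^{-1/2})$. A first moment estimate bounds the probability of the second by $Ct_{j+1}(C\eta_j^{-1/2})^{n_j-1}/n_j!$. Let $\lambda=t_{j+1}$ for the first failing stage, and $\lambda=\infty$ if there is none. The germs in $B_2$ are independent of $\lambda$, so summing over $j$ gives (i).

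For (ii), suppose that a germ produces different plates in the two processes, one of which may be absent. The larger plate contains the smaller, and its interior contains a point which was already transformed in the other process. So it meets $V_{t-}\triangle V'_{t-}$, and this symmetric difference grows at most by that plate.

A discrepancy in $B_2$ therefore requires a time-ordered chain of intersecting plates from $B_5^c$ to $B_2$, each taken from one of the two processes. It has a subchain which crosses $\bar B_4\setminus B_3$ and consists of plates meeting this annulus. Let $\lambda=\infty$. By Lemma \ref{geo}(ii), the plates of the subchain created in stage $j$ have radius less than $L\eta_j$. Hence there are fewer than $n_j$ of them. The diameters in the subchain add up to at most $\sum_j2L\eta_jn_j\le C\eta^{1/3}<1$, which is impossible.
\end{proof}

For a cube $Q$, let $\lambda_Q$ be the version of $\lambda$ obtained by translating and scaling $Q_0$ to $Q$. Set
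\[
\Phi^\circ_\alpha(V,Q)=\E_V\Bigl[\int_{Q\cap V}R^{-\alpha};\ \lambda_Q=\infty\Bigr].
\]
If $V$ is $\eta\ell_Q$-fine on $x_Q+\ell_QA$, this depends only on $V\cap B(x_Q,5\ell_Q)$. If $V$ is admissible and of complexity $n$ in $Q$, then \eqref{restart} with $\tau=\lambda_Q$ gives
\begin{equation}\label{leak}
0\le\Phi_\alpha(V,Q)-\Phi^\circ_\alpha(V,Q)\le C(1+n)\,\omega(\eta)\,\ell_Q^{d-\alpha}\bar\Phi_\alpha .
\end{equation}

Next we show that the process can \emph{trace} any connected set with a prescribed precision $\delta$.

\begin{lem}\label{trace}
For $\delta\in(0,1)$ there are $n_\delta\in\mathbb N$ and $c_\delta>0$ with the following property. Let $(V,Q_0)$ be shielded, and let $\Gamma\subset\bar B_H$ be a compact connected set which meets $V^c$. Let $\tau$ be the arrival time of the $n_\delta$-th germ in $B^*$. With probability at least $c_\delta$, the set $V_\tau$ is $\delta$-fine on $\Gamma$ and $B_1\setminus V_\tau\subset\Gamma^\delta$.
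\end{lem}

\begin{proof}
Let $\delta'=\kappa\delta/4$ and $\xi_0\in\Gamma\cap V^c$. Take a maximal $\delta'/3$-separated subset of $\Gamma$ containing $\xi_0$, and join its points if their distance is at most $\delta'$. This graph is connected. Walking around a spanning tree gives a $\delta'$-dense sequence $\xi_0,\dots,\xi_{n_\delta}$ in $\Gamma$ with steps at most $\delta'$. We allow repetitions, so that its length depends only on $\delta$.

With probability $c_\delta=(|B_{\delta'}|/|B^*|)^{n_\delta}$, the $k$-th germ in $B^*$ falls in $B(\xi_k,\delta')$ for each $k\le n_\delta$. Each of these germs is then within $3\delta'$ of a transformed point. Its plate, if any, has radius at most $3\delta'/\kappa$ and lies in $\Gamma^\delta$. Plates with germs outside $B^*$ do not reach $B_1$.
\end{proof}

\section{A Harnack inequality}\label{s:har}

In this section we prove the central estimate.

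\begin{prop}\label{harnack}
For all $\alpha\in[0,b]$ and every shielded cell $(V',Q_0)$ we have $\bar\Phi_\alpha\le C\,\Phi_\alpha(V',Q_0)$.
\end{prop}

Tracing produces an approximate copy of any configuration. The next lemma turns approximate copies into locally exact ones.

Fix $T>0$ and $m\in\mathbb N$, and let $g=\lceil\log_2m\rceil+2$. For the process started from $U$, we call a ball $W$ \emph{deep} if $2W\subset U$, at most $m$ of the plates present at time $T$ meet $2W$, and all of these have generation larger than $g$.

\begin{lem}\label{tv}
Given $T$, $m$, balls $W,B$ and $\eps>0$, there is $\delta>0$ with the following property. If $U,U'\subset B$ are open and $d_H(U^c,(U')^c)\le\delta$, then for every measurable $\psi$ with values in $[0,1]$
\[
\E_U[\psi(V_T\cap W);\ W\text{ deep}]\le\E_{U'}\,\psi(V_T\cap W)+\eps .
\]
\end{lem}

\begin{proof}
Otherwise there are counterexamples $U_k,U_k',\psi_k$ with $\delta\to0$ and $2W\subset U_k$. By compactness of the Hausdorff metric we may assume that both sequences of complements converge to $U^c$, where $2W\subset U$. By dominated convergence we may condition on the number $n$ and on the marks of the germs in $B\times(0,T]$. Their positions $\mathbf x$, in order of arrival, are then uniform in $B^n$.

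\emph{Step 1: stability of the contacts.} Call $\mathbf x$ \emph{generic} if, for the initial set $U$, the contacts are as in Lemma \ref{contact} and no discarded germ lies on the boundary of a plate. Deleting a discarded germ does not change the plates. Hence almost every $\mathbf x$ is generic, by Fubini's theorem.

Assign radius zero to discarded germs. By induction, all radii are continuous in $(\mathbf x,U^c)$. Consider a small perturbation of $(\mathbf x,U^c)$ with $\mathbf x$ generic. A discarded germ inside a plate remains discarded. A germ in $U^c$ may create a tiny plate, but this meets neither $\bar W$ nor the original plates. Therefore roots remain roots, every other plate keeps its parent, and plates missing $\bar W$ continue to miss it.

Let $G$ be the set of generic $\mathbf x$ for which, starting from $U$, at most $m$ plates meet $\bar W$, all of generation larger than $g$. If $\mathbf x$ is generic and $W$ is deep for infinitely many $U_k$, then $\mathbf x\in G$. It thus suffices to prove the following claim for $U_k$, since it then applies equally to $U_k'$:
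\begin{quote}
The image of $1_G\,d\mathbf x$ under $\mathbf x\mapsto V_T\cap W$, computed from $U_k$, converges in total variation to the image computed from $U$.
\end{quote}
By a countable partition, we may replace $G$ by a measurable subset of a small neighbourhood of one point $\mathbf x\in G$.

\emph{Step 2: pinned plates.} Going backwards in time, call a plate \emph{pinned} if it meets $\bar W$ or has at least two pinned children. A pinned plate of generation at most $2$ would have at least $2^{g-1}>m$ pinned descendants of generation $g+1$. Each of these meets $\bar W$ or has a descendant which does, contradicting $\mathbf x\in G$. So all pinned plates have generation at least $3$.

Call a pinned plate a \emph{top} if its parent is not pinned. Distinct tops have distinct parents, and these parents are not roots. Let $\Theta$ be the vector consisting of the germs of all pinned plates and the radii of all tops. Near $(\mathbf x,U^c)$, this vector determines all pinned plates, and hence $V_T\cap W$, in a way which does not depend on the initial set.

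\emph{Step 3: $\Theta$ is a submersion.} Let $x'+r'S'$ be a child of $x+rS$, and let $h',h$ be the support functions of $S',S$. Contact means that $x'-x\in\partial(rS-r'S')$. Since the curvatures are positive, $r'$ is a smooth function of $(x'-x,r)$. With $\nu'$ the outer normal of the parent at the contact point,
\[
h'(-\nu')\,dr'=\nu'\cdot(dx'-dx)-h(\nu')\,dr .
\]
Thus $\Theta$ is a smooth function of the germs and radii of the roots, which we regard as parameters, and of the remaining germs.

Suppose that $x+rS$ is itself a child, with contact normal $\nu$. The same formula gives $\nabla_xr=\nu/h(-\nu)$. Moving only the germ $x$, we obtain
\[
h'(-\nu')\,\nabla_xr'=-\nu'-\frac{h(\nu')}{h(-\nu)}\,\nu .
\]
This can vanish only if $\nu'=-\nu$. Both contacts of $x+rS$ would then occur at the same point, which genericity excludes.

So for each top there is a direction in which moving the germ of its parent changes its radius to first order. This motion fixes all pinned germs. Among the other tops it affects only those of higher generation. Take these directions, together with the pinned germs, as variables. The corresponding Jacobian of $\Theta$ is triangular with nonzero diagonal.

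\emph{Step 4: conclusion.} Appending suitable linear coordinates to $\Theta$ gives a local diffeomorphism of the non-root germs, which depends smoothly on the parameters. Freeze the germs of the roots. Their radii for $U_k$ converge to their radii for $U$, so the diffeomorphisms converge in $C^1$. By the change of variables formula, the images of a fixed density converge in $L^1$. This is clear for continuous, compactly supported densities and follows by approximation for integrable ones. Projecting onto $\Theta$ and integrating over the frozen germs proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{harnack}]
Let $\Phi,\Phi^\circ,\bar\Phi$ be defined like $\Phi_\alpha,\Phi_\alpha^\circ,\bar\Phi_\alpha$, with $R$ replaced by $\max\{R,r_0\}$ for some $r_0\in(0,1)$. Then $c\le\bar\Phi<\infty$. Magnification only raises the truncation level, so \eqref{restart} and \eqref{leak} remain valid for $\ell_Q\le1$. By monotone convergence it suffices to bound $\bar\Phi$ independently of $r_0$.

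Fix a cell $(V,Q_0)$ and a small $\eps>0$. We will choose parameters $\ell$, $\rho$ and $\delta$, in this order, depending only on $\eps$.

\emph{Step 1: reduction to local functionals.} Divide $Q_0$ into $\ell^{-d}$ cubes $Q$ of small diameter $\ell$, and let $W_Q=B(x_Q,6\ell)$. Put
\begin{equation}\label{par}
\eta=|\log\ell|^{-4},\qquad T=\ell^{-d}\eta^{-d-1},\qquad m=\lceil\eta^{-d-2}\rceil .
\end{equation}
For a set $U$ which is $\eta\ell$-fine on $\bar B(x_Q,5\ell)$, define
\[
\psi_Q(U)=\min\{\Phi^\circ(U,Q),\,C_1m\ell^{d-b}\bar\Phi\},
\]
and let $\psi_Q(U)=0$ otherwise. Then $\psi_Q(U)$ depends only on $U\cap W_Q$, and $\psi_Q(U)\le\Phi(U,Q)$. By \eqref{restart} we can choose $C_1$ so that the cut-off is inactive for admissible $U$ of complexity $m$ in $Q$. Let $\Psi=\sum_Q\psi_Q$.

By Lemma \ref{geo}, outside an event of probability $O(\ell^\infty)$, the set $V_{1+T}$ is $\eta\ell$-fine on $W_Q$ and has complexity $m$ in $Q$. In that case we use \eqref{leak} and $\omega(\eta)=O(\ell^\infty)$. On the exceptional event we use \eqref{restart} and the Cauchy--Schwarz inequality. The plates created up to time $1+T$ contribute at most $C(1+T)$. For small $\ell$ we obtain
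\begin{equation}\label{h1}
\Phi(V,Q_0)\le C(1+T)+\E_V\Psi(V_{1+T})+\eps\bar\Phi .
\end{equation}

\emph{Step 2: most windows are deep.} Start the process from a set $U$ of complexity $n$ in $B_1$. Let $E_k$ be the union of $\partial B_1$, of $B_1\cap\partial U$, and of the sets $B_1\cap\partial P$ for all plates $P$ of generation at most $k$ present at time $T$. Put
\[
M_k=\sup_{0<t\le1}t^{-\beta}|E_k^t| ,\qquad\text{so that}\quad c\le M_0\le C(1+n).
\]
Every plate of generation $k+1$ which meets $B_1$ also meets $E_k$. We estimate the contribution of these plates to $|E_{k+1}^t|$.
\begin{itemize}
\item The $t$-neighbourhoods of those with radius at most $t$ lie in $E_k^{3t}$.
\item For $t\le s\le1$, those with radius in $(s,2s]$ lie in $E_k^{4s}$. There are at most $CM_ks^{\beta-d}$ of them, and each contributes at most $Cts^{d-1}$.
\item At most $C$ have radius larger than $1$, and each contributes at most $Ct$.
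\end{itemize}
Summing over dyadic $s$ gives $M_{k+1}\le CM_k$.

Suppose that $W_Q$ is not deep and $\psi_Q(V_T)>0$, so that $Q$ meets $V_T$. Then either more than $m$ plates meet $2W_Q$, which has probability $O(\ell^\infty)$, or $2W_Q$ meets $E_g$. The latter happens for at most $C^{g+1}(1+n)\ell^{\beta-d}$ cubes. Their total contribution to $\Psi$ is at most $C^{g+2}m\,\ell^{\beta-b}(1+n)\bar\Phi$. Since $C^gm$ is bounded by a power of $|\log\ell|$, we can fix $\ell$ so small that
\begin{equation}\label{h2}
\E_U\Psi(V_T)\le\sum_Q\E_U[\psi_Q(V_T);\ W_Q\text{ deep}]+\eps(1+n)\bar\Phi .
\end{equation}

\emph{Step 3: removing the far field.} We have $\Psi\le C_\ell\bar\Phi$, and $\Psi(U)$ depends only on $U\cap B_1$. Apply Lemma \ref{loc} at scale $\rho$, with $2\rho^{-1/2}$ in place of $\eta$. For large $\rho$ it yields
\begin{equation}\label{h3}
|\E_{\tilde V}\Psi(V_T)-\E_{\tilde V\cap B_{5\rho}}\Psi(V_T)|\le\eps\bar\Phi
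\quad\text{if $\tilde V$ is $2\sqrt\rho$-fine on $\bar B_{5\rho}$.}
\end{equation}
For large $\rho$, the outcomes for which $V_1$ is not $\sqrt\rho$-fine on $\bar B_{5\rho}$ contribute at most $\eps\bar\Phi$ to \eqref{h1}. Fix any other outcome. Let $U=V_1\cap B_{5\rho}$, and let $n$ be the number of plates meeting $B_1$ at time $1$.

By \eqref{h3}, \eqref{h2} and Lemma \ref{tv} there is $\delta\in(0,1)$ such that
\begin{equation}\label{h4}
\E_{V_1}\Psi(V_T)\le\E_{U'}\Psi(V_T)+\eps(3+n)\bar\Phi
\end{equation}
for all open $U'\subset B_{5\rho}$ with $d_H(U^c,(U')^c)\le\delta$.

\emph{Step 4: copying.} Dilate the shielded cell $(V',Q_0)$ by the factor $5\rho$. The set $\Gamma=\bar B_{5\rho H}\setminus U$ is a retract of $U^c$, hence connected, and it meets $(5\rho V')^c$. Trace it with precision $\delta$. By Lemma \ref{trace} this succeeds with probability at least $c_{\rho,\delta}$.

Each successful outcome $\tilde V$ is $2\sqrt\rho$-fine on $\bar B_{5\rho}$, and $U'=\tilde V\cap B_{5\rho}$ may be used in \eqref{h4}. By \eqref{h3} and the Markov property,
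\[
\E_{U'}\Psi(V_T)\le\Phi_\alpha(\tilde V,Q_0)+\eps\bar\Phi .
\]
Again by the Markov property, the expectation of $\Phi_\alpha(\tilde V,Q_0)$ is at most $(5\rho)^d\Phi_\alpha(V',Q_0)$. Averaging over the successful outcomes gives
\[
\E_{V_1}\Psi(V_T)\le C_\eps\Phi_\alpha(V',Q_0)+\eps(4+n)\bar\Phi .
\]
We insert this into \eqref{h1}, use $\E n\le C$, and take the supremum over $V$. This yields
\[
\bar\Phi\le C_\eps+C_\eps\Phi_\alpha(V',Q_0)+C\eps\bar\Phi .
\]
For small $\eps$ the last term can be absorbed. Since $\Phi_\alpha(V',Q_0)\ge c$, the proposition follows.
\end{proof}

\section{Regeneration and the power law in expectation}\label{s:ren}

Our goal here is the following result.

\begin{prop}\label{mean}
We have $a>0$. There is $a_1\in(a,b)$ such that every cell $(V,Q_0)$ admits a number $h_V\in[0,C]$ with
\[
|\E_VX_{Q_0}(r)-h_Vr^a|\le Cr^{a_1}\qquad\text{for all }r>0 .
\]
\end{prop}

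\subsection{Pockets}
If $Y$ is admissible and $B_1\subset Y\subset B_5$, then $(Y,Q_0)$ is shielded, because $H\ge5$. By Proposition \ref{harnack} and \eqref{leak} we can fix $\eta$, for the whole of this section, so small that for all such $Y$
\begin{equation}\label{gain}
\Phi^\circ_\alpha(Y,Q_0)\ge c\,\bar\Phi_\alpha\qquad\text{whenever }\alpha\in[0,b]\text{ and }\bar\Phi_\alpha<\infty .
\end{equation}

\begin{lem}\label{pocket}
There are $n_*\in\mathbb N$ and a probability measure $\pi$ on admissible sets $Y$ with $B_1\subset Y\subset B_5$, such that the following holds. Let $(V,Q_0)$ be shielded, and let $\tau$ be the arrival time of the $n_*$-th germ in $B^*$. On an event in $\F_\tau$ of probability at least $c$, there is an $\F_\tau$-measurable cube $Q'$, the \emph{pocket}, with centre $x'$ and diameter $\ell$, such that:
\begin{itemize}
\item[(i)] $B(x',6\ell)\subset Q_0$, $\ell\ge c$, and the law of $\ell$ is absolutely continuous;
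\item[(ii)] $V_\tau$ is $\eta\ell$-fine on $x'+\ell A$;
\item[(iii)] conditionally on this event, on $Q'$ and on all germs outside $Q_0$ at all times, the set $\ell^{-1}(V_\tau-x')\cap B_5$ has law $\pi$, and the germs in $Q_0$ after time $\tau$ form an independent Poisson process.
\end{itemize}
\end{lem}

\begin{proof}
Fix $\rho$ with $\bar B_{5\rho/\kappa}\subset Q_0$. Let $\zeta$ be the point of $S_1$ with the largest last coordinate, and fix a ball $\bar B(w,6\sigma)\subset B(\zeta,\kappa/8)\setminus S_1$. Let $\Gamma_*$ be the union of $w+\sigma A$ and the shortest segment joining it to $\zeta$. Fix a sequence of balls which traces $\Gamma_*$ from $\zeta$ with precision $\eta\sigma$, as in the proof of Lemma \ref{trace}. We impose three successive requirements on the germs in $B^*$.

First, they trace $(\bar B_H\setminus B_1)\cup\{-te_d:0\le t\le1\}$ with precision $\rho/4$.

Second, the next germ $x$ has mark $1$ and falls in $B(\rho e_d,\rho/4)$. Its plate $P=x+rS_1$ then has $\rho/2\le r\le2\rho/\kappa$. The ball $B'=B(x+r\zeta,\kappa r/4)$ lies in $Q_0$ and above the height $\rho/4$. So it contains no transformed points except those of $P$.

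Third, the following germs fall in the images of the fixed balls under $\xi\mapsto x+r\xi$.

The number of germs involved is fixed, and each requirement has conditional probability at least $c$. Set $x'=x+rw$ and $\ell=r\sigma$. Then (ii) holds by construction, and so does (i) in view of Lemma \ref{contact}.

Under the conditioning in (iii), the germs of the third group are independent and uniform in their balls, with independent marks. Their plates stay in $B'$, so they are determined by these germs and by $P$. After rescaling, their law is therefore always the same. This defines $\pi$. The last assertion is the strong Markov property of the germs in $Q_0$, which are independent of those outside.
\end{proof}

We call a pocket \emph{sealed} if $\lambda_{Q'}=\infty$, where $\lambda_{Q'}$ is computed from the germs after time $\tau$. Define
\[
u(r)=\int\E_Y[X_{Q_0}(r);\ \lambda=\infty]\,\pi(dY).
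\]
By Lemma \ref{loc}(ii), under the conditioning in Lemma \ref{pocket}(iii),
\begin{equation}\label{regen}
X_{Q'}(r)\,1_{\{Q'\text{ sealed}\}}\quad\text{has expectation}\quad\ell^du(r/\ell).
\end{equation}

\subsection{An exploration}
We now decompose a cell pathwise, in rounds. Each \emph{active cell} $(V_t,Q)$ comes with its own stopping time $t$. We describe its treatment after normalizing to $t=0$ and $Q=Q_0$.
\begin{itemize}
\item If the cell is not shielded, wait until time $1$. Declare $Q_0\setminus V_1$ to be \emph{debris}, and activate the Whitney cubes of $Q_0\cap V_1$.
\item If it is shielded, wait until the time $\tau$ of Lemma \ref{pocket}. Declare $Q_0\setminus V_\tau$ to be debris, and activate the Whitney cubes of $(Q_0\setminus\bar Q')\cap V_\tau$. Here $Q'=\emptyset$ if no pocket has formed.
\item If a pocket has formed and $\tau'=\tau+\lambda_{Q'}$ is finite, declare also $Q'\setminus V_{\tau'}$ to be debris. Activate the Whitney cubes of $Q'\cap V_{\tau'}$ at time $\tau'$.
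\end{itemize}
Up to a null set, this partitions the cube into debris, at most one sealed pocket, and the active cells of the next round. Let $\mathcal C_n$ be the family of active cells after $n$ rounds, starting from a cell $(V,Q_0)$.

\begin{lem}\label{gap}
There is $a_2\in(a,b)$ such that $\sum_{n\ge0}\E_V\sum_{\mathcal C_n}\ell_Q^{d-a_2}\le C$ for every initial cell.
\end{lem}

\begin{proof}
By \eqref{cplx} and Lemma \ref{loc}(i), one round multiplies $\E\sum\ell_Q^{d-\alpha}$ by at most $C$ for $\alpha\le b$. In particular $\E\sum_{\mathcal C_n}\ell_Q^{d-b}\le C^n$.

Let $\alpha=0$ or $\alpha<a$. For a small $\eps>0$ define
\[
\mathcal L(V,Q)=\Phi_\alpha(V,Q)/\bar\Phi_\alpha+\eps\,\ell_Q^{d-\alpha}1_{\{(V,Q)\text{ not shielded}\}} .
\]
By Proposition \ref{harnack}, $\mathcal L$ is comparable to $\ell_Q^{d-\alpha}$, uniformly in $\alpha$. By the strong Markov property, $\Phi_\alpha(V,Q)$ equals the expected integral of $R^{-\alpha}$ over the debris and the sealed pocket, plus the expected sum of $\Phi_\alpha$ over the new cells.

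Compare the expected sum of $\mathcal L$ over the new cells with $\mathcal L(V,Q)$. If $(V,Q)$ is not shielded, it is smaller by at least $\frac\eps2\ell_Q^{d-\alpha}$, by Lemma \ref{lyap}. If $(V,Q)$ is shielded, it is smaller by at least $(c-C\eps)\ell_Q^{d-\alpha}$, by Lemma \ref{pocket} and \eqref{gain}. Fixing $\eps$ small, we find $\theta<1$, independent of $\alpha$, with
\[
\E\sum_{\mathcal C_n}\ell_Q^{d-\alpha}\le C\theta^n .
\]
By monotone convergence this also holds for $\alpha=a$. For $a_2=(1-\vartheta)a+\vartheta b$, H\"older's inequality gives the bound $C(\theta^{1-\vartheta}C^\vartheta)^n$. This is summable if $\vartheta>0$ is small.
\end{proof}

\subsection{The renewal equation}
We use Stone's theorem (\cite{Sto}, see also \cite[Chapter VII.2]{Asm}). Let $\mu$ be an absolutely continuous probability measure on $(0,\infty)$ with an exponential moment and with mean $\bar\mu$. Then $\sum_{n\ge0}\mu^{*n}=\mu_1+q(s)\,ds$, where $\mu_1$ is a finite measure, $q$ is bounded, and both $\mu_1([s,\infty))$ and $|q(s)-1/\bar\mu|$ decay exponentially as $s\to\infty$.

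\begin{proof}[Proof of Proposition \ref{mean}]
By Lemma \ref{gap} the volume of the active cells tends to zero. So $Q_0$ is almost surely partitioned, up to a null set, into debris and sealed pockets.

The debris of an active cell is covered by plates whose expected number is at most $C$. Its expected contribution to $X_{Q_0}(r)$ is thus at most $C\min\{r,\ell_Q\}^d\le C\ell_Q^{d-a_2}r^{a_2}$. Let $\nu_V$ be the expected counting measure of the diameters of all pockets formed, sealed or not. By \eqref{regen} and Lemma \ref{gap},
\begin{equation}\label{delay}
\begin{gathered}
\E_VX_{Q_0}(r)=\int\ell^du(r/\ell)\,\nu_V(d\ell)+f_V(r),\\
\int\ell^{d-a_2}\nu_V(d\ell)\le C,\qquad 0\le f_V(r)\le C\min\{1,r^{a_2}\}.
\end{gathered}
\end{equation}

Now start from $Y$ with law $\pi$, and multiply the pathwise decomposition by $1_{\{\lambda=\infty\}}$. This factor depends only on germs outside $Q_0$. Hence \eqref{regen} still applies to each pocket, and we obtain
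\begin{equation}\label{renew}
u(r)=\int\ell^du(r/\ell)\,\nu(d\ell)+f(r).
\end{equation}
Here $\nu\ge0$ and $f\ge0$ obey the bounds in \eqref{delay}. The measure $\nu$ is absolutely continuous and lives on $(0,1)$, and $f$ is nondecreasing. The debris almost surely has positive volume, since the formation of a pocket creates debris. Thus $f(\infty)>0$.

Let $\hat\nu(\alpha)=\int\ell^{d-\alpha}\nu(d\ell)$, which is continuous on $[0,a_2]$. Letting $r\to\infty$ in \eqref{renew} shows that $\hat\nu(0)<1$. As $u$ is bounded, iteration gives
\begin{equation}\label{series}
u(r)=\sum_{n\ge0}\int\ell^df(r/\ell)\,\nu^{*n}(d\ell),
\end{equation}
with multiplicative convolution powers. We claim that
\[
\hat\nu(a)=1 .
\]
For $0<\alpha<a$, the integral $\int_0^\infty u(r)r^{-\alpha-1}dr$ is positive and finite, so \eqref{renew} gives $\hat\nu(\alpha)\le1$. Hence $\hat\nu(a)\le1$. If $\hat\nu(a)<1$, then $\hat\nu(\alpha)<1$ for some $\alpha\in(a,a_2)$. By \eqref{series} and \eqref{delay} we would get $\E_VX_{Q_0}(r)\le Cr^\alpha$ for all cells. Then $\bar\Phi_{\alpha'}<\infty$ for all $\alpha'<\alpha$, contrary to the definition of $a$. This proves the claim. Since $\hat\nu(0)<1$, it also shows that $a>0$.

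Let $\mu$ be the law of $-\log\ell$ under the probability measure $\ell^{d-a}\nu(d\ell)$. Let $F(s)=e^{as}f(e^{-s})$, which decays exponentially as $s\to\pm\infty$. Then \eqref{series} reads $e^{as}u(e^{-s})=\sum_nF*\mu^{*n}(s)$. Stone's theorem yields $a_1\in(a,a_2]$ such that
\begin{equation}\label{uasy}
|u(r)-c_*r^a|\le Cr^{a_1},\qquad c_*=\frac1{\bar\mu}\int_\R F\,ds>0 ,
\end{equation}
for $r\le1$. For $r\ge1$ this estimate is trivial. Inserting it into \eqref{delay} proves the proposition with $h_V=c_*\int\ell^{d-a}\nu_V(d\ell)$.
\end{proof}

\section{The almost sure power law and higher regularity}\label{s:as}

\begin{proof}[Proof of Theorem \ref{main}]
Set $D=d-a$, which lies in $(d-1,d)$ by Propositions \ref{pack} and \ref{mean}. Let $Z(r)=r^{-a}X(r)$. We sum Proposition \ref{mean} over Whitney cubes. For admissible $V$ and $r/2\le r'\le r$ this gives
\begin{equation}\label{glob}
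\E_VZ(r)\le C[V]_a,\qquad|\E_VZ(r)-\E_VZ(r')|\le C[V]_{a_1}r^{a_1-a}.
\end{equation}
From now on the process starts from $\Omega$, and constants may depend on $\Omega$. The first bound shows that $X(0)=0$ almost surely, so the plates cover almost all of $\Omega$.

For small $r$ let $\ell=r^{(1+a)/2}$, and let $\eta$ and $T$ be given by \eqref{par}. We write $\lesssim$ for bounds up to powers of $|\log\ell|$.

\emph{Step 1: the state at time $T$.} Let $1\le t\le T$ and $s=t^{-1/d}/\eta$. Outside an event of probability $O(\ell^\infty)$, the set $V_t$ is $s$-fine everywhere, and then $|V_t|\le X(s/\kappa)$. Thus $\E|V_t|\lesssim t^{-a/d}$. The number $n_T$ of plates at time $T$ therefore satisfies
\[
\E n_T=\int_0^T\E|V_t|\,dt\lesssim\ell^{a-d}.
\]
Summing $\E X(s)\le Cs^a$ over dyadic scales gives $\E\sum_{r_k>\ell}r_k^{d-1}\le C\ell^{a-1}$. Splitting $V_T$ according to whether the distance to $V_T^c$ exceeds $\ell$, we obtain
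\[
\E[V_T]_{a_1}\le\ell^{-a_1}\E|V_T|+C\ell^{1-a_1}\Bigl(1+\E\sum_{k\le n_T}(r_k+\ell)^{d-1}\Bigr)\lesssim\ell^{a-a_1}.
\]
The plates present at time $T$ contribute at most $Cn_Tr^d$ to $X(r)$. We apply \eqref{glob} to $V_T$ and find, for $r/2\le r'\le r$,
\[
\E\bigl|\E[Z(r)-Z(r')\mid\F_T]\bigr|\lesssim(r/\ell)^{d-a}+(r/\ell)^{a_1-a}.
\]

\emph{Step 2: fluctuations after time $T$.} Cover $\Omega$, up to a null set, by $C\ell^{-d}$ grid cubes $Q$ of diameter $\ell$. Consider the contribution of $Q\cap V_T$ to $X(r)$. By Lemmas \ref{geo}(iii) and \ref{loc}, outside an event of probability $O(\ell^\infty)$, it equals the same quantity for the process restarted from $V_T\cap B(x_Q,5\ell)$.

These localized variables are bounded by $\ell^d$. Given $\F_T$, each is independent of all but $C$ of the others, so their sum has conditional variance at most $C\ell^d$. As $d\ge2$,
\[
\E\bigl|Z(r)-\E[Z(r)\mid\F_T]\bigr|\le Cr^{-a}\ell^{d/2}\le Cr^{(1-a)/2},
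\]
and the same bound holds for $Z(r')$.

\emph{Step 3: convergence.} Steps 1 and 2 give $\E|Z(r)-Z(r')|\le Cr^{\eps_0}$, with $\eps_0>0$ independent of $\Omega$. Hence $Z(r)$ has a limit $Z_*$ in $L^1$, and $\E|Z(r)-Z_*|\le Cr^{\eps_0}$. Along $s_j=j^{-3/\eps_0}$, the Borel--Cantelli lemma gives $|Z(s_j)-Z_*|\le1/j$ for large $j$. Since $X$ is monotone and $s_j/s_{j+1}=1+O(1/j)$, almost surely
\[
X(r)=Z_*r^a+O(r^{a+\eps}),\qquad\eps=\min\{\eps_0/3,1/2\}.
\]
An integration by parts now yields
\[
\#\{k:r_k>r\}=\frac1{|S|}\int_{(r,\infty)}s^{-d}\,dX(s)=\Xi\,r^{-D}+O(r^{\eps-D}),\qquad\Xi=\frac{aZ_*}{D|S|}.
\]

\emph{Step 4: positivity.} With $\lambda$ as in Section \ref{s:ren}, let
\[
p_*=\int\PP_Y\Bigl(\lambda=\infty,\ \limsup_{r\to0}r^{-a}X_{Q_0}(r)>0\Bigr)\pi(dY).
\]
Each $Y$ is a ball with finitely many plates removed, and so it satisfies \eqref{D}. By Step 3, $r^{-a}X_{Q_0}(r)\le Z(r)$ is uniformly integrable under $\PP_Y$ along any sequence $r\to0$. By Proposition \ref{mean}, its mean is bounded uniformly in $Y$. Thus $p_*=0$ would imply $r^{-a}u(r)\to0$, contradicting \eqref{uasy}.

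At any time $t$ the set $V_t$ is almost surely nonempty, by Lemma \ref{contact}. A largest ball $B(x_Q,\ell_Q)\subset V_t$ defines a shielded cell. Lemmas \ref{pocket} and \ref{loc} then give $\PP(Z_*>0\mid\F_t)\ge cp_*>0$. By L\'evy's zero--one law, $Z_*>0$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
The maps obtained by filling the first $k$ plates are uniformly Lipschitz and equal $Mx$ outside $\Omega$. They converge to $y$. The plates cover almost all of $\Omega$, so $y$ solves \eqref{incl}. By Theorem \ref{main}, $\sum_kr_k^{d-sp}$ is finite if and only if $sp<d-D$.

Write $|\cdot|_{s,p,U}$ for the Gagliardo seminorm on $U$. By scaling,
\[
|\nabla y|^p_{s,p,\Omega}\ge\sum_kr_k^{d-sp}\,|\nabla z_{i_k}|^p_{s,p,S_{i_k}} .
\]
No $\nabla z_i$ is constant, because $M\notin K$, and almost surely every shape occurs. This proves that the stated conditions are necessary.

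Conversely, assume these conditions and let $G_i=(\nabla z_i-M)1_{S_i}$. Since $G_i$ is bounded and $sp<1$, we have $|G_i|_{s,p,\R^d}<\infty$. The function $\nabla y-M$ is a sum of rescaled copies of the $G_i$. For almost every pair of points, at most two of these copies contribute to the difference of its values. Hence
\[
|\nabla y|^p_{s,p,\Omega}\le2^{p-1}\sum_kr_k^{d-sp}\,|G_{i_k}|^p_{s,p,\R^d}<\infty .\qedhere
\]
\end{proof}

\end{document}
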